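\documentclass[12pt]{amsart}

\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ind}[1]{\mathbf{1}_{\left\{#1\right\}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\Var}{\operatorname{Var}}
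\newcommand{\Cov}{\operatorname{Cov}}

\begin{document}

\title[Vacant set of random walk on transitive graphs]{Phase transition for the vacant set left by random walk on fast mixing transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider simple random walk run for time $u|G_n|$ on finite vertex-transitive graphs $G_n$ which converge locally to an infinite graph $G$, and whose diameter is at most a small universal power of their volume. We prove that the vacant set has a giant component for $u<u_{\star}(G)$ and none for $u>u_{\star}(G)$, where $u_{\star}(G)$ is the critical parameter of random interlacements on $G$. Outside a countable set of levels the giant component is unique, and its density is the percolation probability of the interlacement vacant set. The graphs need not be expanders or have large girth, and $G$ may be amenable. We also prove the analogue of Schramm's locality conjecture for $u_{\star}$ among infinite transitive graphs that grow faster than a fixed polynomial.
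\end{abstract}

\maketitle

\section{Introduction}

Benjamini and Sznitman \cite{BS08} asked how the set of vertices not yet visited by a random walk on a large finite graph falls apart as time goes on. Random interlacements, introduced in \cite{Sz10} and extended to transient graphs in \cite{Tei09}, describe this vacant set near a typical vertex. It is expected that they also govern its global structure. In \cite{Was13} this expectation is formulated as a general principle: whenever the graphs mix fast enough, the giant vacant component should disappear at the critical level of random interlacements on their local limit.

So far the principle has been confirmed in two kinds of geometry. The first is that of locally tree-like graphs, namely random regular graphs and expanders of large girth \cite{CTW11,CF13}, and the giant component of the Erd\H{o}s-R\'enyi graph \cite{Was13}. There the vacant components can be compared with branching processes. The second is the discrete torus, where, after partial results in \cite{BS08,TW11}, the problem was solved in a series of papers culminating in \cite{DGRST23a}, see also \cite{GRS25}. These proofs depend on the geometry of the lattice.

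In this work we prove the principle for all vertex-transitive graphs of bounded degree whose mixing time is at most a small power of the volume.

To state the result we need some notation. All graphs are connected, simple and locally finite. Transitive graphs $G_n$ converge locally to $G$ if, for every $r$, their rooted balls of radius $r$ are eventually isomorphic to that of $G$. For an infinite transient transitive graph $G$, let $\theta_G(u)$ be the probability that a given vertex lies in an infinite component of the vacant set of random interlacements at level $u$ (see Section~\ref{sec:ri} for the normalization), and let
\[ u_{\star}(G)=\inf\{u>0:~\theta_G(u)=0\}\in[0,\infty]. \]
On a finite transitive graph $G_n$, let $(X_k)_{k\geq0}$ be simple random walk started at a uniform vertex, and let
\[ \cV_n^u=G_n\setminus\{X_k:~0\leq k\leq u|G_n|\} \]
be its vacant set at level $u>0$. We write $\cC_1$ and $\cC_2$ for the largest and second largest component of an induced subgraph. Throughout the paper, $d=10^4$.

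\begin{theorem} \label{thm1}
Let $G_n$ be finite transitive graphs converging locally to an infinite graph $G$, and assume that
\begin{equation} \diam(G_n)\leq|G_n|^{1/d}. \label{eq:diam} \end{equation}
\begin{itemize}
\item For $u<u_{\star}(G)$ there is $\zeta>0$ such that $\lim_{n}\PP\big[|\cC_1(\cV_n^u)|\geq\zeta|G_n|\big]=1$.
\item For $u>u_{\star}(G)$, $|\cC_1(\cV_n^u)|/|G_n|\to0$ in probability.
\end{itemize}
Moreover, at every continuity point $u$ of $\theta_G$, hence for all but countably many $u$,
\begin{equation} \frac{|\cC_1(\cV_n^u)|}{|G_n|}\to\theta_G(u) \quad\text{and}\quad \frac{|\cC_2(\cV_n^u)|}{|G_n|}\to0 \qquad\text{in probability.} \label{eq:density} \end{equation}
\end{theorem}

The diameter is at most twice the mixing time, so \eqref{eq:diam} holds for every sequence with mixing time $|G_n|^{o(1)}$. By \cite{BT16} it holds for all Cayley graphs of large non-abelian finite simple groups. It also holds for many sequences with amenable limit, such as lamplighter graphs over cycles or tori, and tori of high dimension.

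The same proof shows that the critical parameter depends only on the local structure of the graph.

\begin{theorem} \label{thm2}
Let $G_n$ be infinite transitive graphs converging locally to $G$, none of which has polynomial growth of degree at most $d$. Then
\[ \lim_{n\to\infty}u_{\star}(G_n)=u_{\star}(G), \]
and $\theta_{G_n}(u)\to\theta_G(u)$ at every continuity point $u$ of $\theta_G$.
\end{theorem}

For Bernoulli percolation, the counterpart of Theorem~\ref{thm2} is Schramm's locality conjecture, proved in \cite{EH23}. The counterpart of Theorem~\ref{thm1} was studied for expanders in \cite{BNP11} and for finite transitive graphs in \cite{Eas24}. The vacant set differs from Bernoulli percolation in having correlations of unbounded range and no finite energy property, and we do not use these results.

The difficulty in both theorems is to show that components which are large on a bounded scale keep growing. The proof has three steps. In the first we compare Poisson processes of random walk paths of length at most $T$, for different $T$. We show that the effect of one additional path on a monotone event is almost additive in its length. Consequently, increasing $T$ costs only a small change of level and the removal of very rare balls, which we call defects. Couplings of this kind were constructed on $\ZZ^m$ in \cite{DGRST23b}. Our argument uses no information on the graph beyond an upper bound on the heat kernel.

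The second step is a finite-size criterion for the model with paths of bounded length. Roughly, if large components have $t$ contacts with any deterministic set that confines them, then after a small decrease of the level they have $t^{3/2}$ contacts, and their volume has grown by a factor $t^{1/2}$. The idea of collecting contacts through vertices that connect to both sides of a cut is taken from the proof of supercritical sharpness for Bernoulli percolation in \cite{DERST26}. We also use the resampling of the configuration outside an explored component, as in \cite{Cer15}.

The third step finds a scale $T$ at which the criterion is satisfied. It rests on an alternative that goes back to \cite{DGRS23,DGRST23a}: either disconnecting a ball is very unlikely at some scale, or disconnection is so cheap that the defects can be absorbed in a change of level. We show that the second option is impossible below $u_{\star}$.

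\begin{remark}
Opening a given path of length $T$ by lowering the level has probability $e^{-CT}$, while our defects have density $e^{-T^{10}}$. The gap between these two orders is the reason for taking $d$ large. We have not optimized $d$, and the method does not reach tori of low dimension. Unlike the results for tori and tree-like graphs cited above, Theorem~\ref{thm1} bounds the small components only by $o(|G_n|)$. Whether $0<u_{\star}(G)<\infty$ is a question about $G$ alone, which we neither need nor address.
\end{remark}

Section~\ref{sec:not} collects notation and standard facts. The three steps are carried out in Sections~\ref{sec:coupling}, \ref{sec:growth} and~\ref{sec:initial}, and Section~\ref{sec:proof} combines them to prove the theorems.

\section{Notations and preliminaries} \label{sec:not}

All levels are taken from a fixed compact interval $J\subset(0,\infty)$, which in applications contains the levels of interest in its interior. Constants $c,C$ may change from line to line. Unless stated otherwise they depend only on $J$ and the degree $D$ of the graph, and the integer $T$ is larger than such a constant. We omit integer parts where they do not matter. A function of a vertex set is local if it depends on finitely many vertices. We write $U\preceq U'$ if the random sets $U,U'$ can be coupled so that $U\subset U'$. Equivalently, $\EE f(U)\leq\EE f(U')$ for all increasing local $f$.

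\subsection{Graphs and random walks}
We use the same letter for a graph and its vertex set, put $N=|G|\leq\infty$, and fix a vertex $o$. The ball of radius $r$ around $x$ is $B(x,r)$, and $S^{(r)}$ is the set of vertices within distance $r$ of $S$.

Tessera and Tointon \cite{TT20} proved that there is $c_0=c_0(d)>0$ such that, in a transitive graph with $|B(o,r)|\geq r^d$ for some $r\leq\diam(G)$,
\begin{equation} |S^{(1)}\setminus S|\geq c_0|S|^{1-1/d} \label{eq:iso} \end{equation}
whenever $|S|\leq|B(o,r)|/2$. We call a transitive graph of degree $D$ \emph{admissible} if \eqref{eq:iso} holds for all finite $S$ with $|S|\leq N/2$. In both theorems $G_n$ is admissible for large $n$, and hence so is $G$. From now on all graphs are admissible. An infinite admissible graph satisfies $|B(o,r)|\geq cr^d$.

Let $P_x$ be the law of simple random walk started at $x$, let $p_s(x,y)=P_x[X_s=y]$, which is symmetric, and let $\tilde H_S=\inf\{s\geq1:~X_s\in S\}$. It is standard (see e.g.~\cite{MP05}) that \eqref{eq:iso} implies
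\begin{equation} p_s(x,y)\leq C\max\{s^{-d/2},N^{-1}\}. \label{eq:heat} \end{equation}
If $G$ is finite, Cheeger's inequality gives a spectral gap of at least $cN^{-2/d}$. So if $N$ is large, $\ell\geq N^{3/d}$, and $\tau-\ell$ is an independent Binomial($\ell,\frac12$) variable, then
\begin{equation} \big|N P_x[X_{\tau}=y]-1\big|\leq N^{-10}. \label{eq:mix} \end{equation}

\subsection{Poisson processes}
Let $\omega$ be a Poisson process with intensity $\mu$ on a countable set, and write $\nabla_wF(\omega)=F(\omega+w)-F(\omega)$. We use the following facts, see \cite{LP18}.
\begin{itemize}
\item Mecke formula: $\sum_w\mu(w)\EE[g(w,\omega+w)]=\EE\sum_{w\in\omega}g(w,\omega)$ for $g\geq0$.
\item Russo formula: $\partial\,\EE F/\partial\mu(w)=\EE\nabla_wF$.
\item Harris inequality: increasing functions of $\omega$ are positively correlated.
\item Poincar\'e inequality: $\Var F\leq\sum_w\mu(w)\EE[(\nabla_wF)^2]$.
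\end{itemize}
If $0\leq\nabla_wF\leq\beta$ and $\sum_w\mu(w)\nabla_wF\leq m$, then by \cite[Proposition 3.1]{Wu00}
\begin{equation} \PP[F>\EE F+s]\leq\exp\Big\{-\frac{s}{2\beta}\log\Big(1+\frac sm\Big)\Big\}. \label{eq:wu} \end{equation}
If in addition $F=\sum_{w\in\omega}g(w)$, the exponential Chebyshev inequality gives
\begin{equation} \PP[F<\EE F-s]\leq e^{-s^2/(2\beta m)}. \label{eq:lower} \end{equation}

\subsection{Random interlacements} \label{sec:ri}
On an infinite graph, the vacant set $\cV^u$ of random interlacements is characterized by
\[ \PP[S\subset\cV^u]=e^{-u\capa(S)},\qquad \capa(S)=\sum_{x\in S}P_x[\tilde H_S=\infty], \]
for finite $S$, see \cite{Tei09}. This corresponds to edge weights $1/D$. With unit weights, as in \cite{Was13}, the same vacant set would have level $u/D$.

A \emph{path} $w$ is a finite sequence of vertices in which consecutive terms are neighbours. Its length $|w|$ is the number of terms, and we also write $w$ for the set of its vertices. Let $\nu(w)=D^{1-|w|}$. On paths of a given length, $\nu$ is the law of random walk started from the counting measure. It is invariant under reversal, and its restriction to a subinterval of times is again $\nu$. Set
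\[ L=L_T=\lceil T^{1/100}\rceil,\qquad \lambda^T_a=\Big(\frac{2}{T(T+1)}+a^{-3}\Ind{a\geq L}\Big)\Ind{1\leq a\leq T}. \]
Let $\cI_T^u$ be the union of a Poisson process of paths with intensity $u\lambda^T_{|w|}\nu(w)$, and let $\cU_T^u=G\setminus\cI_T^u$. The term $a^{-3}$ supplies short paths, which will be used to join long ones.

Decomposing at the last visit to $S$ gives
\begin{equation} \nu\big(|w|=a,~w\cap S\neq\emptyset\big)=\sum_{j=0}^{a-1}\sum_{x\in S}P_x[\tilde H_S>j]. \label{eq:last} \end{equation}
Hence, on an infinite graph, the finite-dimensional distributions of $\cU_T^u$ converge to those of $\cV^u$ as $T\to\infty$. We denote by $\theta_{G,T}(u)$ the probability that $o$ lies in an infinite component of $\cU_T^u$.

No path of length at most $T$ meets both $K^{(1)}$ and the complement of $K^{(T)}$. This gives the following \emph{spatial Markov property}. If a random set $K$ is found by an exploration that looks at $\cU_T^u$ only in $K^{(1)}$, then given this exploration, $\cU_T^u$ has its unconditioned law outside $K^{(T)}$.

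Finally, let $\Xi(\ell,\eta)$ be the union of a Poisson process in which each path of length at most $\ell$ has intensity $\eta$. It is always independent of everything else. The next lemma shows that lowering the level is at least as good as declaring such paths vacant.

\begin{lemma} \label{lem:sprinkle}
Let $U$ be the complement of a Poisson process of paths of length at most $T+1$ with intensity $\mu$. Let $\gamma$ be a finite set, and let $m$ be the total intensity of the paths meeting $\gamma$. For increasing local $f$,
\begin{equation} \EE[f(U\cup\gamma)-f(U)]\leq e^{m}\sum_{w:\,w\cap\gamma\neq\emptyset}\mu(w)\EE[f(U)-f(U\setminus w)]. \label{eq:open} \end{equation}
Consequently, for $\ell\geq T$,
\begin{equation} \cU_T^u\cup\Xi(\ell,\eta)\preceq\cU_T^{u-\eta e^{C\ell}}. \label{eq:sprinkle} \end{equation}
\end{lemma}

\begin{proof}
Multiply the intensity of the paths meeting $\gamma$ by $s\in[0,1]$. The resulting law has density at most $e^m$ with respect to the original one, and for $s=0$ the vacant set contains $U\cup\gamma$. Integrating the Russo formula over $s$ gives \eqref{eq:open}.

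For \eqref{eq:sprinkle}, condition on $\Xi$ and sum \eqref{eq:open} over all paths $\gamma$ of length at most $\ell$. Here $m\leq C\ell$, and each $w$ meets at most $e^{C\ell}$ of these paths. Thus $\varphi(u,\eta)=\EE f(\cU_T^u\cup\Xi(\ell,\eta))$ satisfies $\partial_\eta\varphi\leq-e^{C\ell}\partial_u\varphi$, and we integrate.
\end{proof}

\section{Coupling of processes} \label{sec:coupling}

In this section we compare the sets $\cI_T^u$ with each other, with random interlacements and with the random walk. Let $\cD_T$ be the union of the balls $B(x,4T)$ centred at the points of an independent Poisson process with intensity $e^{-T^{10}}$ per vertex. These are the defects.

\begin{proposition}~\label{prop:coupling}
\begin{enumerate}
\item If $G$ is infinite, then $\theta_{G,T}(u-C/L)\geq\theta_G(u)$.
\item If $N\geq T^{25}$, then $\cI_{T+1}^u\preceq\cI_T^{u+C/(TL)}\cup\cD_T$.
\item Let $u<u'$, let $G$ be finite and $T=\lfloor N^{1/25}\rfloor$. The stationary walk can be coupled with $\cI_T^{u'}$ so that $\{X_k:~k\leq uN\}\subset\cI_T^{u'}$ with probability tending to one as $N\to\infty$.
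\end{enumerate}
\end{proposition}

Note that the changes of level in (2) are summable over $T$. Parts (1) and (2) are proved by interpolation, with the following common notation. Assume $N\geq T^{25}$. By \eqref{eq:heat},
\begin{equation} p_s(x,y)\leq T^{-20}\ \text{ for }s\geq L,\qquad \sum_{s\leq T}p_s(x,x)\leq C. \label{eq:small} \end{equation}
Let $\omega$ be a Poisson process of paths with intensity $\mu_{|w|}\nu(w)$, where $\mu$ is a convex combination of $u\lambda^{T+1}$ and $u'\lambda^T$, and let $\cI$ be the union of its paths. Then $\mu_a\geq cT^{-2}$ for $a\leq T$, and $\sum_aa\mu_a\leq C$. For an increasing local function $F$ of $\cI$, which we also regard as a function of $\omega$, put
\[ \delta_a=\sum_{|w|=a}\nu(w)\EE\nabla_wF,\qquad \Sigma=\sum_{a\leq T}\delta_a,\qquad \Lambda_j=\sum_a\lambda^j_a\delta_a\quad(j=T,T+1). \]
The sequence $\delta_a$ is non-decreasing. As $\mu$ moves linearly from $u'\lambda^T$ to $u\lambda^{T+1}$, the derivative of $\EE F$ is $u\Lambda_{T+1}-u'\Lambda_T$. We have $\Lambda_T\geq\Sigma/T^2$ and
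\begin{equation} \Lambda_{T+1}-\Lambda_T=\frac{2}{(T+1)(T+2)}\Big(\delta_{T+1}-\frac{2\Sigma}{T}\Big)+\frac{\delta_{T+1}}{(T+1)^3}-\frac{\delta_L}{L^3}\Ind{L_{T+1}>L_T}. \label{eq:Lambda} \end{equation}
The first term would vanish if $\delta_a$ were additive in $a$. The next two subsections show that this is approximately so.

\subsection{Shortening the paths}

\begin{lemma} \label{lem:super}
Let $G$ be infinite, and let $F$ be the indicator that no path in $G\setminus\cI$ leads from $o$ to distance $R$. Uniformly in $R$, for $1\leq a,b\leq T$,
\[ \delta_{a+b+L}\geq\delta_b+(1-T^{-1})\delta_a-e^{-T}\delta_{T+1}. \]
\end{lemma}

\begin{proof}
From a path of length $a+L+b$ keep only the initial part $w$ of length $a$ and the final part $w'$ of length $b$, and write
\[ F(\omega+w+w')-F(\omega)=\nabla_{w'}F(\omega)+\nabla_wF(\omega+w'). \]
The first term contributes $\delta_b$. Let $y$ be the last vertex of $w$. By the Mecke formula, the second term contributes
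\[ \sum_{|w|=a}\nu(w)\EE[Z_y\nabla_wF],\qquad\text{where } Z_y=\mu_b^{-1}\sum_{w'\in\omega,\,|w'|=b}p_{L+1}(y,w'_1) \]
and $w_1'$ is the first vertex of $w'$. We have $\EE Z_y=1$, so by \eqref{eq:lower} and \eqref{eq:small} the event $\cA_y=\{Z_y<1-T^{-1}\}$ has probability at most $e^{-T^{15}}$.

Let $\omega_y$ be $\omega$ without the paths starting in $B(y,L+1)$. The event $\cA_y$ is decreasing and depends only on the removed paths. Since $\nabla_wF(\omega)\leq F(\omega+w)-F(\omega_y)$, the Harris inequality given $\omega_y$ yields
\[ \EE[\mathbf 1_{\cA_y}\nabla_wF]\leq e^{-T^{15}}\big(\EE\nabla_wF+\EE[F(\omega)-F(\omega_y)]\big). \]
If $F(\omega)\neq F(\omega_y)$, then making $B(y,2T)$ vacant creates a connection from $o$ to distance $R$. Reroute this connection through $y$ between its first and last visit to the ball. This shows that it is enough to make vacant one path through $y$ of length at most $4T+1$. Summing \eqref{eq:open} over these paths and over $y$, we get
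\[ \sum_y\EE[F(\omega)-F(\omega_y)]\leq e^{CT}\sum_\ell\mu_\ell\delta_\ell\leq e^{CT}\delta_{T+1}. \]
The lemma follows, since $Z_y\geq1-T^{-1}$ outside $\cA_y$.
\end{proof}

\begin{proof}[Proof of part $(1)$ of Proposition~\ref{prop:coupling}]
Sum Lemma~\ref{lem:super} over the $T-L$ pairs with $a+b+L=T+1$. Since $\sum_{a\leq T-L}\delta_a\geq\Sigma-L\delta_{T+1}$, this gives
\[ \delta_{T+1}\geq(1-CL/T)\,2\Sigma/T. \]
Next apply the lemma with $a=L$ and $b=L,3L,5L,\dots$ as long as $b+2L\leq T/2$. As $\delta_{\lfloor T/2\rfloor}\leq2\Sigma/T$, we obtain
\[ \delta_L\leq CLT^{-2}\Sigma+2e^{-T}\delta_{T+1}. \]
Inserting both bounds in \eqref{eq:Lambda} gives $\Lambda_{T+1}\geq(1-\epsilon_T)\Lambda_T$, where
\[ \epsilon_T=CLT^{-2}+CL^{-2}\Ind{L_{T+1}>L_T}. \]
Hence $\EE F(\cI_{T+1}^u)\geq\EE F(\cI_T^{(1-\epsilon_T)u})$. Since $\sum_{j\geq T}\epsilon_j\leq C/L_T$, the claim follows by iterating, using the convergence of $\cU_j^u$ to $\cV^u$, and letting $R\to\infty$.
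\end{proof}

\subsection{Lengthening the paths}
For the opposite inequality no part of a long path may be discarded. We cover it by two shorter paths and a short connecting piece. The shorter paths are prolonged at random, so that the places where the connecting piece is attached cannot be recognized. Set
\[ A=\lceil T^{0.95}\rceil,\qquad \Delta=\sum_x\EE[F(\cI\cup B(x,4T))-F(\cI)]. \]

\begin{lemma} \label{lem:sub}
For every increasing local $F$ and $1\leq a,b\leq T-3A$,
\[ \delta_{a+b}\leq(1+C/L)(\delta_{a+3A}+\delta_{b+3A})+T^{0.3}\delta_{3L+1}+e^{-T^{11}}\Delta. \]
\end{lemma}

\begin{proof}
Let $h_\omega(z)$ be the number of paths of $\omega$ containing $z$, a Poisson variable with bounded mean, and let $H=\{z:~h_\omega(z)\geq L\}$. Define
\begin{align*}
Y_y&=\sum_{s=L}^{3L+1}\sum_zp_s(y,z)\,(2h_\omega(z)-L)_+,\\
Z_{y,s}&=A^{-2}\sum_{\beta,\beta'=1}^A\mu_{b+L+\beta+\beta'}^{-1}\sum_{W\in\omega,\,|W|=b+L+\beta+\beta'}p_s(y,W_{\beta+b}),\qquad L\leq s\leq3L,
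\end{align*}
where $W_k$ is the $k$-th vertex of $W$. Note that $(2h_\omega-L)_+\geq h_\omega$ on $H$. We have $\EE Y_y\leq e^{-L}$ and $\EE Z_{y,s}=1$. By \eqref{eq:small}, both variables satisfy the assumptions of \eqref{eq:wu} with increments at most $CT^{-18}$ and $m\leq CL$. Therefore
\[ \EE(Y_y-T^{-3})_+\leq e^{-3T^{11}},\qquad \EE(Z_{y,s}-1-T^{-1})_+\leq e^{-3T^{11}}. \]

For a path $W$ of length at most $T$, let $Y(W)=\max_{y\in W}Y_y$ and $Z(W)=\max_{y\in W,\,s}Z_{y,s}$. These are increasing functions of the paths of $\omega$ contained in $B=B(W_1,4T)$. On the other hand $\nabla_WF\leq F(\cI\cup B)-F(\cI)$, and the right hand side is decreasing in these paths. The Harris inequality thus gives, for $\ell\leq T$,
\begin{equation} \begin{split}
\sum_{|W|=\ell}\nu(W)\EE[Y(W)\nabla_WF]&\leq T^{-3}\delta_\ell+e^{-2T^{11}}\Delta,\\
\sum_{|W|=\ell}\nu(W)\EE[Z(W)\nabla_WF]&\leq(1+T^{-1})\delta_\ell+e^{-2T^{11}}\Delta.
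\end{split} \label{eq:YZ} \end{equation}

By monotonicity it suffices to bound $\sum_w\nu(w)\EE\nabla_wF$, where the sum runs over paths $w=(w_k)_{-a<k<3L+b}$. Call $w$ \emph{regular} if neither $w_{[0,L]}$ nor $w_{[2L,3L]}$ is contained in $H$.

\smallskip
\emph{Irregular paths.} Suppose that $w_{[0,L]}\subset H$. This part of $w$ is already occupied, so with $w^-=w_{(-a,0]}$ and $w^+=w_{[L,3L+b)}$,
\[ \nabla_wF(\omega)\leq\Ind{w_0\in H}\nabla_{w^+}F(\omega)+\Ind{w_L\in H}\nabla_{w^-}F(\omega+w^+). \]
In the first term we sum over the part of $w$ before time $L$, which turns the indicator into $\sum_{z\in H}p_L(w_L,z)\leq Y(w^+)$. In the second we sum over the part after time $0$ and apply the Mecke formula to $w^+$. This leaves $\nabla_{w^-}F(\omega)$ multiplied by at most
\[ CT^2\sum_{z\in H}p_L(w_0,z)h_\omega(z)\leq CT^2Y(w^-). \]
The case $w_{[2L,3L]}\subset H$ is symmetric. By \eqref{eq:YZ}, irregular paths contribute at most
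\begin{equation} CT^{-1}(\delta_{a+3A}+\delta_{b+3A})+CT^2e^{-2T^{11}}\Delta. \label{eq:irregular} \end{equation}

\emph{Regular paths.} Let $\alpha,\alpha',\beta,\beta'$ be independent and uniform in $\{1,\dots,A\}$. We build two paths $W^+$ and $W^-$, in this order.

Let $j\in[0,L]$ be minimal such that $z=w_{3L-j}$ satisfies $h_\omega(z)\leq L$. Take the reversal of $w_{[3L-j,3L+b)}$, which ends at $z$. Prolong it by independent random walk steps, $\beta$ at the beginning and $L-j+\beta'$ at the end. The result $W^+$ has length $b+L+\beta+\beta'$, and $z$ is its vertex number $\beta+b+j$.

Let $i\in[0,L]$ be minimal such that $y=w_i$ satisfies $h_{\omega+W^+}(y)\leq L$. It exists because $w_{[0,L]}\not\subset H$. Prolong $w_{(-a,i]}$ in the same way, by $\alpha$ steps at the beginning and $L-i+\alpha'$ at the end, to obtain $W^-$.

With $\gamma=w_{[i,3L-j]}$ we have $w\subset W^+\cup W^-\cup\gamma$, and so
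\begin{equation} \nabla_wF(\omega)\leq\nabla_{W^+}F(\omega)+\nabla_{W^-}F(\omega+W^+)+\nabla_\gamma F(\omega+W^++W^-). \label{eq:three} \end{equation}
We restrict to the event that the final prolongations of $W^+$ and $W^-$ visit their starting points $z$ and $y$ at most $L$ times each, the initial visit included. Given $\omega$ and $w$, this has probability at least $1-C/L$ by \eqref{eq:small}. So the regular paths contribute at most $(1+C/L)(S_1+S_2+S_3)$, where $S_1,S_2,S_3$ come from the three terms of \eqref{eq:three} on this event.

Fix $\omega$ and $\alpha,\alpha',\beta,\beta'$. The triple $(W^-,\gamma,W^+)$ determines $w$ and the added steps. Every step has weight $1/D$, so each possible triple has weight $\nu(W^-)\nu(\gamma)\nu(W^+)$. Moreover, $(j,z)$ is a function of $(\omega,W^+,\beta)$, $(i,y)$ is a function of $(\omega+W^+,W^-,\alpha)$, and $\gamma$ goes from $y$ to $z$ in $3L-i-j\geq L$ steps.

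The total weight of the outcomes with a given $W^+$ is at most $\nu(W^+)$. Hence $S_1\leq\delta_{b+3A}$.

In $S_2$ we sum over $\gamma$ and apply the Mecke formula to $W^+$. Then $\nu(W^-)\nabla_{W^-}F(\omega)$ is multiplied by at most
\[ A^{-2}\sum_{\beta,\beta'}\mu_{b+L+\beta+\beta'}^{-1}\sum_{W^+\in\omega,\,|W^+|=b+L+\beta+\beta'}p_{3L-i-j}(y,z), \]
where now $(i,y)$ depends only on $(\omega,W^-,\alpha)$, and terms with undefined $i$ or $j$ are omitted. The terms with $j=0$ add up to at most $Z_{y,3L-i}$. If $j>0$, the vertex $z'$ preceding $z$ on $W^+$ lies in $H$, and $p_s(y,z)\leq Dp_{s+1}(y,z')$. As $z'$ lies on $h_\omega(z')$ paths, these terms add up to at most $CT^2Y_y$. By \eqref{eq:YZ},
\[ S_2\leq(1+C/T)\delta_{a+3A}+CT^2e^{-2T^{11}}\Delta. \]

In $S_3$ we apply the Mecke formula to both $W^-$ and $W^+$. Then $\nu(\gamma)\nabla_\gamma F(\omega)$ is multiplied by at most $CT^4A^{-4}$ times the number of tuples $(W^-,W^+,\alpha,\alpha',\beta,\beta')$ with $W^\pm\in\omega$ that are compatible with $\gamma$. For such a tuple to exist, the first vertex $y$ of $\gamma$ must lie on at most $L+1$ paths of $\omega$. The path $W^-$ is one of them, and its vertex number $\alpha+a+i$ is one of its last $L$ visits to $y$. Once this visit and $i$ are chosen, $\alpha$ and $\alpha'$ are determined. The same holds at the other end of $\gamma$, which lies on at most $L+2$ paths. So there are at most $CL^6$ tuples. Summing over the possible lengths of $\gamma$,
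\[ S_3\leq C(T/A)^4L^7\delta_{3L+1}\leq CT^{0.27}\delta_{3L+1}. \]
Together with \eqref{eq:irregular} these bounds prove the lemma.
\end{proof}

\begin{proof}[Proof of part $(2)$ of Proposition~\ref{prop:coupling}]
Average Lemma~\ref{lem:sub} over $3A<a\leq T-3A$ with $b=T+1-a$. This gives
\[ \delta_{T+1}\leq(1+C/L)\,2\Sigma/T+T^{0.3}\delta_{3L+1}+e^{-T^{11}}\Delta. \]
By the definition of $\lambda^T$, $\delta_{3L+1}\leq CL^3\Lambda_T$. Thus \eqref{eq:Lambda} implies
\begin{equation} \Lambda_{T+1}\leq\big(1+C/(TL)\big)\Lambda_T+e^{-T^{11}}\Delta. \label{eq:Lambdaup} \end{equation}
Let $u'=(1+C/(TL))u$. Move the intensity linearly from $u\lambda^{T+1}$ to $u'\lambda^T$, and at the same time raise the intensity of the defects from $0$ to $e^{-T^{10}}$. Let $f$ be increasing and local. Given the current union $\cD$ of the defects, we apply \eqref{eq:Lambdaup} to $F=f(\,\cdot\cup\cD)$. The derivative of $\EE f(\cI\cup\cD)$ is then the average over $\cD$ of
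\[ u'\Lambda_T-u\Lambda_{T+1}+e^{-T^{10}}\Delta\geq0. \qedhere \]
\end{proof}

\subsection{The random walk}
As in \cite{CTW11,TW11}, we assemble the walk from independent segments joined by bridges. Here the bridges must be found inside $\cI_T^{u'}$ as well.

\begin{proof}[Proof of part $(3)$ of Proposition~\ref{prop:coupling}]
Since $L\geq N^{3/d}$, we can use \eqref{eq:mix} with $\ell=L$. We split the Poisson process according to the two terms of $\lambda^T$.

From the first term we keep the paths of length greater than $2A$, and call them long. With high probability their number $m$ is of order $N/T$, and their total length is $(u'-o(1))N$. Given their lengths they are independent stationary walks. By \eqref{eq:small} the number of their visits to a given vertex has an exponential tail, so with high probability no vertex is visited more than $L$ times. We call the first $A$ times of a long path its entrances, and the last $A$ times its exits.

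The second term contains a Poisson process of \emph{bridges} with intensity $L^{-4}\sum_yP_y[(X_k)_{k\leq\tau}\in\cdot\,]$. Number the exits located at each vertex, and likewise the entrances. Give each bridge a uniform label in $\{1,\dots,L\}^2$. Assign the bridge to the exit at its first vertex and the entrance at its last vertex that carry these numbers, if they exist. By \eqref{eq:mix}, after a further thinning, the pairs of an exit and an entrance receive independent Poisson numbers of bridges with mean exactly $L^{-6}/(2N)$. On the unlikely event that a vertex is visited more than $L$ times, we supply such bridges artificially. Then, given the lengths, these numbers are independent of the long paths.

Start with any long path, and repeatedly follow a bridge from an exit of the current path to an entrance of an unused one. We make these choices by looking only at the numbers of bridges leaving the current path. While at least $m/L$ paths are unused, the number of available bridges is Poisson with mean at least $A^2mL^{-7}/(2N)\geq\sqrt T$. So with high probability we use all but $m/L$ long paths. Concatenating the bridges and the segments between the chosen entrances and exits gives a path in $\cI_T^{u'}$ of length at least
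\[ (u'-o(1))N-2Am-mT/L>uN+1. \]
Given the choices, the segments are independent stationary walks, and the bridge from $y$ to $z$ has law $P_y[\,\cdot\mid X_\tau=z]$. By \eqref{eq:mix}, the concatenation is within total variation distance $CN^{-9}$ of a stationary walk.
\end{proof}

\section{Growth of vacant components} \label{sec:growth}

In this section we prove the finite-size criterion. It describes the components that remain when a deterministic set $\Gamma\subset G$ is removed.

A set $Q$ is \emph{$(r,t,v)$-rich} if $|Q\cap\Gamma^{(r)}|\geq t$ or $|Q|\geq v$. A \emph{$\kappa$-routing} in a set $U$ is a family of paths in $U\setminus\Gamma$ with distinct starting points, all ending in $\Gamma^{(r)}$, such that no vertex lies on more than $\kappa$ of them. The paths are called routes, and their starting points are called routed.

A random set $U$ has property $\cP(r,\kappa,t,v,\vartheta)$ \emph{at $\Gamma$} if one can define, jointly with $U$, a random $\kappa$-routing in $U$ such that for all $x\notin\Gamma$,
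\[ \PP\big[x\text{ is routed, or lies in an $(r,t,v)$-rich component of }U\setminus\Gamma\big]\geq\vartheta. \]
If $\Gamma$ is not mentioned, the property is meant at every $\Gamma$. At $\Gamma=\emptyset$ it says that each vertex is in a component of size at least $v$ with probability at least $\vartheta$. The property passes from $U$ to $U'$ whenever $U\preceq U'$. We always assume $r,\kappa,v\geq1$.

For finite $S\subset G\setminus\Gamma$, let $K(S;U)$ be the union of the components of $(U\cup S)\setminus\Gamma$ that meet $S$.

\begin{proposition} \label{prop:growth}
Let $t\geq C$, $\vartheta\geq t^{-1/20}$ and $\kappa'\geq(\kappa t^4)^{1.01}$. Suppose that $U=\cU_T^u$ has $\cP(r,\kappa,t,v,\vartheta)$ at every superset of $\Gamma$, and that $N\geq vt^2$ or $|\Gamma|\geq\kappa'$. Then, with $\Xi=\Xi(r+T+1,t^{-1/4})$, for every finite $S\subset G\setminus\Gamma$,
\[ \PP\big[|K(S;U)|\geq\kappa',~K(S;U\cup\Xi)\text{ is not $(r+T,t^{3/2},vt^{1/2})$-rich}\big]\leq e^{-\sqrt t}. \]
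\end{proposition}

\begin{proof}
Put $Z_2=\Gamma^{(r+T)}$ and $\sigma(Q)=|Q\cap Z_2|/t+|Q|/v$. Write $\Xi$ as the union of $t^{3/4}$ independent layers of intensity $1/t$, and add them to $U$ one at a time. Let $K$ and $K'$ be the values of $K(S;\cdot)$ before and after a layer is added. We claim that, given $K$ and its earlier values,
\begin{equation} \EE\big[e^{-\sigma(K'\setminus K)}\big]\leq1-c\vartheta^2, \label{eq:gain} \end{equation}
provided $|K|\geq\kappa'$ and $K$ is not $(r+T,t^{3/2},vt^{1/2})$-rich. A set that is not rich in this sense has $\sigma<2\sqrt t$. So \eqref{eq:gain} and the Markov inequality bound the probability in the proposition by $\exp\{2\sqrt t-c\vartheta^2t^{3/4}\}\leq e^{-\sqrt t}$.

To prove \eqref{eq:gain}, fix such a $K$ and set
\[ \Gamma'=\Gamma\cup K^{(T)},\qquad Z_1=K^{(r+T)}\setminus Z_2. \]
By the spatial Markov property $U\setminus\Gamma'$ has its unconditioned law, and we can use the hypothesis at $\Gamma'$. Note that $(\Gamma')^{(r)}\subset Z_1\cup Z_2$.

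\smallskip
\emph{Step 1: types of vertices.} Stop every route at its first visit to $Z_1\cup Z_2$. Give each vertex of $Z_1\cup Z_2$, vacant or not, the trivial route consisting of itself. Now each vertex lies on at most $\kappa+1$ routes. Let $Q_x$ be the component of $x$ in $U\setminus\Gamma'$. For each $x$, one of the following events has probability at least $\vartheta/4$:
\begin{center}
\begin{tabular}{ll}
$(R_1)$\quad $|Q_x\cap Z_1|\geq t/2$, \qquad & $(S_1)$\quad $x$ is routed to $Z_1$,\\
$(R_2)$\quad $\sigma(Q_x)\geq1/2$, & $(S_2)$\quad $x$ is routed to $Z_2$.
\end{tabular}
\end{center}
Choose one such event as the type of $x$, taking $S_j$ for $x\in Z_j$. Let $G_j$ be the set of vertices of type $R_j$ or $S_j$. Given $K$, this is a deterministic partition of $G$, with $\Gamma\subset G_2$ and
\[ |G_1|\geq|K\setminus Z_2|\geq\kappa'-t^{3/2}\geq\kappa'/2. \]

\emph{Step 2: marks.} Split the new layer into independent halves $\Xi'$ and $\Xi''$. For each $z\in Z_1$ fix a geodesic from $z$ to $K$. It avoids $\Gamma$ because $z\notin Z_2$. Let $M_1$ be the set of $z\in Z_1$ whose geodesic is one of the paths of $\Xi'$. Let $M_2$ be an auxiliary set that contains each $z\notin K\cup\Gamma$ independently with probability $1-e^{-\sigma(\{z\})}$. Then \eqref{eq:gain} is equivalent to
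\begin{equation} \PP[K'\cap M_2\neq\emptyset]\geq c\vartheta^2. \label{eq:gain2} \end{equation}
Let $\cM_j$ be the union of $M_j$ and the components of $U\setminus\Gamma'$ meeting $M_j$. Note that $\cM_1\subset K'$.

Let $Y\subset G_j$ be a finite set of at least $\kappa t^4$ vertices of the same type, disjoint from $K\cup\Gamma$ if $j=2$. Then
\begin{equation} \PP\big[|Y\cap\cM_j|\geq c\vartheta|Y|/t\big]\geq c\vartheta. \label{eq:side} \end{equation}
Indeed, a vertex of type $R_j$ lies in $\cM_j$ with probability at least $c\vartheta$, which is more than enough. For type $S_j$, with probability at least $\vartheta/8$ there are $\vartheta|Y|/8$ vertices of $Y$ routed to $Z_j$. Such a vertex is in $\cM_j$ if the end of its route is in $M_j$. Different ends are in $M_j$ independently with probability at least $c/t$, and each serves at most $\kappa+1$ routes. So the number of these routes ending in $M_j$ has mean at least $c\vartheta|Y|/t\geq\kappa+1$, and variance at most the square of its mean. The Paley-Zygmund inequality gives \eqref{eq:side}.

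\smallskip
\emph{Step 3: the cut.} Suppose first that $|G_1|\geq vt^2/2$. Apply \eqref{eq:side} to a set $Y\subset G_1$ with $|Y|\geq\max\{vt^2/4,\kappa t^4\}$. With probability at least $c\vartheta$ we get $|K'|\geq c\vartheta vt\geq|K|+v$, and \eqref{eq:gain} follows.

Otherwise $G_1$ is finite. Since $N\geq vt^2$ or $|\Gamma|\geq\kappa'$, also $|G_2|\geq\kappa'/2$. By \eqref{eq:iso} there are $c(\kappa')^{1-1/d}$ pairwise disjoint edges between $G_1$ and $G_2$. Discard those meeting $K\cap Z_2$, of which there are at most $t^{3/2}$. Among the others we find $\kappa t^4$ edges such that, for $j=1,2$, the set $Y_j$ of their endpoints in $G_j$ consists of vertices of a single type. Every vertex of these edges, and of routes starting there, is outside $Z_2$ or has a neighbour outside $Z_2$. It is therefore at distance more than $T$ from $\Gamma$.

Suppose that the types are $R_1$ and $R_2$, and take one edge $\{x,y\}$. By the Harris inequality both events occur with probability at least $\vartheta^2/16$. Then $Q_x=Q_y$, and with conditional probability at least $c$ this component meets $M_1$. In that case $Q_y\subset K'\setminus K$, which proves \eqref{eq:gain}.

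In the remaining case, $Y_i$ has type $S_i$ for some $i$. Let $j$ be the other index, and explore $\cM_j$. By \eqref{eq:side}, with probability at least $c\vartheta$ there are $c\vartheta\kappa t^3$ vertices of $Y_i$ adjacent to $\cM_j$. By the spatial Markov property there is a copy $\tilde U$ of $U$, independent of this exploration, that agrees with $U$ outside $\Gamma'\cup\cM_j^{(T)}$. Equip $\tilde U$ with its routing. With probability at least $c\vartheta$, at least $c\vartheta^2\kappa t^3$ of the vertices just found are routed to $Z_i$ in $\tilde U$.

For each of these routes, let $z$ be its end and $z'$ its last vertex in $\cM_j^{(T)}$. The part of the route after $z'$ lies in $U\setminus\Gamma'$. We can select $c\vartheta^2t^3\geq t^2$ routes with distinct vertices $z$ and distinct vertices $z'$. Call such a route successful if $z\in M_i$ and a fixed geodesic from $z'$ to $\cM_j$ is one of the paths of $\Xi''$. These events are independent and have probability at least $ct^{-2}$, so one of them occurs with probability at least $c$. The geodesic has at most $T$ steps, so it avoids $\Gamma$. A successful route therefore connects $M_1$ to $M_2$ in $(U\cup\Xi'')\setminus\Gamma$. Since $M_1\subset K'$, this proves \eqref{eq:gain2}.
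\end{proof}

The proposition can be iterated in the following form.

\begin{lemma} \label{lem:iterate}
Let $t,\vartheta,\kappa'$ be as in Proposition~\ref{prop:growth}, let $v\geq\kappa'$, and set $u'=u-t^{-1/4}e^{C(r+T)}$ and $\vartheta'=\vartheta-e^{-\sqrt t}$.
\begin{enumerate}
\item If $\cU_T^u$ has $\cP(r,\kappa,t,v,\vartheta)$ at every superset of $\Gamma$, and $N\geq vt^2$ or $|\Gamma|\geq\kappa'$, then $\cU_T^{u'}$ has $\cP(r+T,\kappa,t,vt^{1/2},\vartheta')$ at $\Gamma$.
\item If $\cU_T^u$ has $\cP(r,\kappa,t,v,\vartheta)$ and $N\geq vt^2$, then $\cU_T^{u'}$ has $\cP(r+T,\kappa',t^{3/2},vt^{1/2},\vartheta')$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:sprinkle} it suffices to prove the properties for $U\cup\Xi$, where $U=\cU_T^u$. For (1) keep the routing. Only the case that the component of $x$ in $U\setminus\Gamma$ has at least $v$ vertices needs attention, and there Proposition~\ref{prop:growth} applies with $S=\{x\}$.

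For (2), take the components of $U\setminus\Gamma$ that are adjacent to $\Gamma$ and have fewer than $\kappa'$ vertices, and route all their vertices. With probability at least $\vartheta$, the component of $x$ in $U$ has at least $v\geq\kappa'$ vertices. Then $x$ is routed or $|K(\{x\};U)|\geq\kappa'$, and we use the proposition again.
\end{proof}

\section{The initial scale} \label{sec:initial}

Lemma~\ref{lem:iterate} is useful only when $t$ is much larger than $e^{CT}$. To cope with the defects, we also need $v$ much smaller than $e^{T^{10}}$. In this section we find a scale where $\cP$ holds with such parameters. Here $K(S;U)$ is always taken with $\Gamma=\emptyset$. Define the disconnection probability
\[ q_T(u)=\PP\big[|K(B(o,4T);\cU_T^u)|<e^{T^3}\big]. \]

\begin{proposition}~\label{prop:initial}
\begin{enumerate}
\item Let $G$ be infinite, $u'<u$, and $\theta_{G,T}(u)>0$ for all large $T$. Then $q_T(u')\leq e^{-T^4}$ for infinitely many $T$.
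\item Let $t=e^{T^2}$, $N\geq t^{32}$ and $q_T(u)\leq e^{-T^4}$. Suppose that the component of $o$ in $\cU_T^u$ has at least $t^{20}$ vertices with probability at least $\vartheta$. Then $\cU_T^{u-t^{-1/5}}$ has $\cP(9T,t^{10},t,t^{20},\vartheta-t^{-1})$.
\end{enumerate}
\end{proposition}

We first bound disconnection probabilities for fixed $T$, with no control of the dependence on $T$.

\begin{lemma} \label{lem:fixedT}
Let $G$ be infinite, $\theta_{G,T}(u)>0$ and $u'<u$. If $S$ is finite and $|S|$ is large enough, depending on $G,T,u,u'$, then
\[ \PP\big[K(S;\cU_T^{u'})\text{ is finite}\big]\leq\exp\{-|S|^{1/45}\}. \]
\end{lemma}

\begin{proof}
Let $U=\cU_T^u$ and $\vartheta=\theta_{G,T}(u)$, and fix a large $t_0$. Given $\Gamma$ and $x\notin\Gamma$, consider the event that the component $Q$ of $x$ in $U\setminus\Gamma$ satisfies $\kappa_0<|Q|<\infty$ and $|Q\cap\Gamma^{(1)}|<t_0$. The paths of length one located in $\Gamma$ are independent of $U\setminus\Gamma$. Given the event, they cover all neighbours of $Q$ in $\Gamma$ with probability at least $c(T,t_0)>0$, and then $Q$ is a finite component of $U$ with more than $\kappa_0$ vertices. So for large $\kappa_0$ the event has probability at most $\vartheta/2$, uniformly in $\Gamma$ and $x$. Routing all components of size at most $\kappa_0$ that are adjacent to $\Gamma$, we see that $U$ has $\cP(1,\kappa_0,t_0,v,\vartheta/2)$ for every $v$.

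Now iterate part (2) of Lemma~\ref{lem:iterate} with
\[ t_{k+1}=t_k^{3/2},\qquad \kappa_{k+1}=(\kappa_kt_k^4)^{1.01},\qquad r_k=1+kT. \]
If $t_0$ is large enough, the level decreases in total by less than $u-u'$, and the last parameter of $\cP$ stays above $\vartheta/4\geq t_0^{-1/20}$. The ratio $\log\kappa_k/\log t_k$ converges to $4.04/0.49<10$, so $\kappa_k\leq t_k^{10}$ for large $k$. Given a large set $S$, choose $k$ with $t_{k+1}^{10}\leq|S|<t_{k+2}^{10}=t_k^{45/2}$. By Proposition~\ref{prop:growth} at stage $k$, with $\Gamma=\emptyset$ and $v\to\infty$, and by \eqref{eq:sprinkle}, the probability in question is at most $e^{-\sqrt{t_k}}\leq\exp\{-|S|^{1/45}\}$.
\end{proof}

\begin{proof}[Proof of part $(1)$ of Proposition~\ref{prop:initial}]
Assume that $q_T(u')>e^{-T^4}$ for all $T\geq T_0$. By monotonicity the same holds at every level $s\geq u'$. Fix a finite set $S$, and let $F$ be the indicator that no vacant path leads from $S^{(1)}$ to distance $R$ from $o$. We claim that for $T\geq T_0$, $s\geq u'$ and $R$ large in terms of $S$ and $T$,
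\begin{equation} \EE F(\cI_T^s\cup\cD_T)\leq\EE F\big(\cI_T^{s+e^{-T}}\big). \label{eq:absorb} \end{equation}

Let $B_x=B(x,4T)$, and let $\cA_x$ be the event $\{|K(B_x;\cU_T^s)|<e^{T^3}\}$, which is increasing in the paths. Let $\cI=\cI_T^s\cup\cD$ for a fixed set $\cD$. On $\cA_x$ no vacant path from $S^{(1)}$ to distance $R$ can meet $B_x$, so $F(\cI)=F(\cI\cup B_x)$. By the Harris inequality,
\[ \Cov(F(\cI),\mathbf 1_{\cA_x})\geq q_T(s)\,\EE[F(\cI\cup B_x)-F(\cI)]. \]
Let $\Phi$ be the sum of $\mathbf 1_{\cA_x}$ over $x\in B(o,R+4T)$. The other balls $B_x$ do not affect $F$. If adding a path $w$ causes $\cA_x$, then $x$ is within distance $4T+1$ either of $w$, or of a component of $\cU_T^s\setminus w$ that is adjacent to $w$ and has fewer than $e^{T^3}$ vertices. Hence $\nabla_w\Phi\leq M:=e^{T^3+CT}$.

Let $\cN$ count the paths of the process that meet a ball on which both $F$ and $\Phi$ are determined. Then $M\cN-\Phi$ is increasing, so the Harris inequality and the Mecke and Russo formulas give
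\[ \Cov(F,\Phi)\leq M\Cov(F,\cN)=Ms\,\partial_s\EE F. \]
Altogether,
\[ \sum_x\EE[F(\cI\cup B_x)-F(\cI)]\leq e^{2T^4}\partial_s\EE F(\cI). \]
Averaged over the defects, the left hand side is the derivative with respect to their intensity. Lowering this intensity from $e^{-T^{10}}$ to $0$ while raising $s$ by $e^{-T}$ proves \eqref{eq:absorb}.

Enlarge $T_0$ so that $\theta_{G,T_0}(u)>0$ and
\[ u''=u'+\sum_{T\geq T_0}\big(C/(TL_T)+e^{-T}\big)<u. \]
Let $T_1>T_0$ and $S=B(o,4T_1)$. Apply part (2) of Proposition~\ref{prop:coupling} and \eqref{eq:absorb} alternately for $T=T_1-1,\dots,T_0$, and let $R\to\infty$. With Lemma~\ref{lem:fixedT} we get, for large $T_1$,
\[ q_{T_1}(u')\leq\PP\big[K(S;\cU_{T_1}^{u'})\text{ is finite}\big]\leq\PP\big[K(S;\cU_{T_0}^{u''})\text{ is finite}\big]\leq\exp\{-cT_1^{d/45}\}. \]
This contradicts the assumption.
\end{proof}

\begin{proof}[Proof of part $(2)$ of Proposition~\ref{prop:initial}]
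Let $U=\cU_T^u$. Call a vertex \emph{covered} if a component of $U$ with at least $t^{20}$ vertices comes within distance $4T+1$ of it. Since $e^{T^3}>t^{20}e^{CT}$, a given vertex is uncovered with probability at most $q_T(u)$. Call $x$ \emph{safe} if, given $U$, an independent walk from $x$ meets an uncovered vertex within $t$ steps with probability at most $1/4$. By the Markov inequality, $x$ is unsafe with probability at most $4(t+1)e^{-T^4}\leq1/(2t)$.

Fix $U$ and $\Gamma$, and let ``rich'' mean $(9T,t,t^{20})$-rich. Consider a component of $U\setminus\Gamma$ with at least $t^{10}$ safe vertices. We show that with probability at least $1-1/(2t)$ it lies in a rich component of $(U\cup\Xi(9T,t^{-1}))\setminus\Gamma$. Add $\Xi$ in $t$ layers of intensity $t^{-2}$, and suppose that the current component $K$ is not rich.

Then $Q=K^{(4T+1)}$ has at most $t^{21}$ vertices, and $P_x[X_t\in Q]\leq1/4$ by \eqref{eq:heat}. Let $Y$ be the set of covered vertices at distance exactly $4T+2$ from $K$. From each safe $x\in K$ the walk hits $Y$ within $t$ steps with probability at least $1/2$. By the symmetry of $p_s$,
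\[ t^{10}/2\leq\sum_{x\in K}\sum_{s=1}^t\sum_{y\in Y}p_s(x,y)\leq t|Y|. \]

For $y\in Y$ choose a path of length at most $9T$ that starts in $K$, passes through $y$, and ends at a vertex $z\in B(y,4T+1)$ whose component in $U$ has at least $t^{20}$ vertices. Note that $z\notin K$. Since $|K\cap\Gamma^{(9T)}|<t$, for all but $te^{CT}$ vertices $y$ the path starts outside $\Gamma^{(9T)}$, and then it avoids $\Gamma$. This leaves at least $t^8$ distinct paths. With probability at least $1-e^{-t^6}$, one of them belongs to the next layer.

The component of $z$ in $U\setminus\Gamma$ is disjoint from $K$, and it has $t^{20}$ vertices or is adjacent to $\Gamma$. So $K$ becomes rich or gains a new vertex in $\Gamma^{(9T)}$. After $t$ such layers it is rich, as claimed.

Finally, route the safe vertices of those components of $U\setminus\Gamma$ that are adjacent to $\Gamma$ and have fewer than $t^{10}$ safe vertices. Let $x\notin\Gamma$ be safe, with a component of size at least $t^{20}$ in $U$. Then $x$ is routed, or its component in $U\setminus\Gamma$ is already rich, or that component is of the kind treated above. We conclude by \eqref{eq:sprinkle}.
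\end{proof}

\section{Proof of main results} \label{sec:proof}

Both theorems follow from the next proposition.

\begin{proposition} \label{prop:main}
Let admissible graphs $G_n$ converge locally to an infinite graph $G$. Let $u'<u$, and assume that $\theta_{G,T}(u)\geq T^{-2}$ for all large $T$. Then the following holds for infinitely many $T$, with $\vartheta=\theta_{G,T}(u)-e^{-T}$.
\begin{enumerate}
\item If the $G_n$ are infinite, then $\theta_{G_n}(u')\geq\vartheta$ for all large $n$.
\item If the $G_n$ are finite, then $\liminf_n\EE|\cC_1(\cV_n^{u'})|/|G_n|\geq\vartheta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $u'<u_2<u_1<u$. By part (1) of Proposition~\ref{prop:initial} there are arbitrarily large $T$ with $q_T(u_1)\leq e^{-T^4}$ on $G$. Fix such a $T$ and set
\[ t_0=e^{T^2},\qquad t_{k+1}=t_k^{3/2},\qquad T_k=\big\lceil\sqrt{\log t_k}\,\big\rceil,\qquad r_k=9T+20\sum_{i<k}T_i\leq CT_k. \]
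The probabilities in part (2) of Proposition~\ref{prop:initial} depend only on a ball of fixed radius, so for large $n$ they are the same on $G_n$ as on $G$. From now on we work on $G_n$, with $N=|G_n|$. We obtain, for $k=0$,
\begin{equation} \cU_{T_k}^{s_k}\text{ has }\cP(r_k,t_k^{10},t_k,t_k^{20},\vartheta_k), \label{eq:stage} \end{equation}
where $s_0=u_1-t_0^{-1/5}$ and $\vartheta_0=\theta_{G,T}(u)-t_0^{-1}$.

Assume \eqref{eq:stage} and $N\geq t_k^{32}$. Apply part (1) of Lemma~\ref{lem:iterate} nineteen times and then part (2) once, always with $\kappa'=t_k^{15}$. Each application lowers the level by at most $t_k^{-1/5}$. The first four parameters of $\cP$ become $r_{k+1},t_{k+1}^{10},t_{k+1},t_{k+1}^{20}$.

Next remove the independent defects $\cD_j$, $T_k\leq j<T_{k+1}$, and discard the routes meeting them. That a vertex is routed or lies in a rich component is witnessed by a vacant set of at most $t_{k+1}^{20}=t_k^{30}$ vertices. The defects meet this set with probability at most
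\[ t_k^{30}\sum_{j\geq T_k}D^{4j+1}e^{-j^{10}}\leq t_k^{-1}. \]
By part (2) of Proposition~\ref{prop:coupling}, \eqref{eq:stage} thus holds for $k+1$ with
\[ s_{k+1}=s_k-20t_k^{-1/5}-\sum_{j=T_k}^{T_{k+1}-1}\frac{C}{jL_j},\qquad \vartheta_{k+1}=\vartheta_k-2t_k^{-1}. \]
If $T$ is large, then $\inf_ks_k>u_2$ and $\vartheta_k\geq\vartheta\geq t_0^{-1/20}$ for all $k$, which justifies the applications of Lemma~\ref{lem:iterate}.

If $G_n$ is infinite, \eqref{eq:stage} holds for all $k$. So the component of $o$ in $\cU_{T_k}^{u'}$ has at least $t_k^{20}$ vertices with probability at least $\vartheta$. Since $\cU_{T_k}^{u'}$ converges to $\cV^{u'}$, part (1) follows.

If $G_n$ is finite, stop at the first $k$ with $t_k^{32}>N$, and write $t=t_k$. Apply part (1) of Lemma~\ref{lem:iterate} another $24$ times, now only at sets with $|\Gamma|\geq t^{15}$. We get $U=\cU_{T_k}^s$ with $s=s_k-o(1)$ as $n\to\infty$, which has $\cP(r,t^{10},t,t^{32},\vartheta/2)$ at all these sets, for some $r\leq CT_k$. As $t^{32}>N$, a set can now be rich only by having many vertices near $\Gamma$. By \eqref{eq:stage}, the expected number of vertices in components of $U$ of size at least $t^{20}$ is at least $\vartheta N$. We show that a further small decrease of the level merges all these components.

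Condition on the component $Q$ of a given vertex in $U$, assume $|Q|\geq t^{20}$, and put $\Gamma=Q^{(T_k)}$. By the spatial Markov property we can apply Proposition~\ref{prop:growth} to all singletons $S$. Outside an event of probability $Ne^{-\sqrt t}$, every component of $U\setminus\Gamma$ of size at least $t^{15}$ is connected in $U\cup\Xi$ to $t^{3/2}$ vertices of $Q^{(r+2T_k)}$. The same then holds for every component of $U$ of size at least $t^{20}$. Indeed, such a component either has $t^{3/2}$ vertices in $\Gamma$, or is split by $\Gamma$ into at most $Dt^{3/2}$ parts, one of which has size at least $t^{15}$. With probability at least $1-e^{-t}$, a further independent set $\Xi(r+2T_k+1,t^{-1/4})$ contains a geodesic from one of these $t^{3/2}$ vertices to $Q$. A union bound over pairs of vertices and \eqref{eq:sprinkle} give
\[ \EE\big|\cC_1\big(\cU_{T_k}^{s_k-o(1)}\big)\big|\geq(\vartheta-o(1))N. \]

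Since $N<e^{32T_k^2}$, with high probability all $\cD_j$ with $j\geq T_k$ are empty. By part (2) of Proposition~\ref{prop:coupling}, the last bound therefore also holds for $\cU^{u_2}_{\lfloor N^{1/25}\rfloor}$. By part (3) it holds for $\cV_n^{u'}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
It suffices to prove \eqref{eq:density}. The first two statements follow from it because $\cV_n^u$ decreases in $u$, and continuity points of the monotone function $\theta_G$ are dense. So let $u$ be a continuity point, and write $N=|G_n|$.

Let $u<u_1<u_2$ with $\theta_G(u_2)>0$. By part (1) of Proposition~\ref{prop:coupling}, $\theta_{G,T}(u_1)\geq\theta_G(u_2)$ for large $T$. Apply Proposition~\ref{prop:main} to the levels $u<u_1$ and let $u_2\downarrow u$. This gives
\begin{equation} \liminf_{n\to\infty}\EE|\cC_1(\cV_n^u)|/N\geq\theta_G(u), \label{eq:lowerbound} \end{equation}
which is trivially true also if $\theta_G(u)=0$.

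For the upper bound let $u'<u$ and $M=\lfloor\sqrt N\rfloor$. Cut the walk into segments of length $M$, separated by gaps of independent durations $\tau$ as in \eqref{eq:mix}, with $\ell=N^{3/d}$. This shows that the walk can be coupled with a Poisson process of paths of length $M$ and intensity $u'\nu/M$, with vacant set $U$, so that $\cV_n^u\subset U$ with high probability. By \eqref{eq:last} and \eqref{eq:heat}, the law of $U$ in a ball of fixed radius converges to that of $\cV^{u'}$ on $G$.

Let $V_k$ be the number of vertices in components of $U$ of size at least $k$. Adding a path changes $V_k$ by at most $C(k)M$, so the Poincar\'e inequality gives $\Var V_k\leq C(k)NM=o(N^2)$. Hence $V_k/N$ converges in probability to the probability that the component of $o$ in $\cV^{u'}$ has at least $k$ vertices. Letting $k\to\infty$ and $u'\uparrow u$, we see that for every $\epsilon>0$, with high probability,
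\[ |\cC_1(\cV_n^u)|+|\cC_2(\cV_n^u)|\leq(\theta_G(u)+\epsilon)N. \]
Together with \eqref{eq:lowerbound} this proves \eqref{eq:density}.
\end{proof}

For Theorem~\ref{thm2} we need one more estimate for fixed $T$, which follows by the method of \cite{DRT19}.

\begin{lemma} \label{lem:meanfield}
If $G$ is infinite, $\theta_{G,T}(u)>0$ and $u'<u$, then $\theta_{G,T}(u')\geq c(u-u')/T$.
\end{lemma}

\begin{proof}
Let $f_m(s)$ be the probability that $o$ is connected to distance $m$ in $\cU_T^s$, and let $\Sigma_m=\sum_{k<m}f_k$. Note that $f_0\geq c$ and $1-f_m\geq c$. The event is a function of the independent variables recording which paths are present. The OSSS inequality (see \cite{DRT19}) bounds its variance by the sum, over these variables, of the probability that a given decision tree reveals the variable times the probability that resampling it changes the outcome. By the Russo formula, the latter probabilities add up to at most $-2sf_m'$.

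Use the decision tree that explores, inside $B(o,m)$, the vacant components meeting the sphere of radius $k$, where $k$ is uniform in $\{1,\dots,m\}$. A path is revealed only if it meets this sphere or has a neighbour connected to it. This has probability at most $CT\Sigma_m/m$. Hence
\[ -f_m'\geq\frac cT\,\frac{m}{\Sigma_m}\,f_m. \]
By \cite[Lemma 3.1]{DRT19}, this differential inequality implies that there is $s_1$ such that $f_m(s)\to0$ for $s>s_1$, and $\lim_mf_m(s)\geq c(s_1-s)/T$ for $s<s_1$. By assumption $s_1\geq u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
As in the proof of \eqref{eq:lowerbound}, Propositions~\ref{prop:coupling} and~\ref{prop:main} give $\liminf_n\theta_{G_n}(u')\geq\theta_G(u)$ whenever $u'<u$. In particular $\liminf_nu_{\star}(G_n)\geq u_{\star}(G)$. By \eqref{eq:heat}, capacities of finite sets converge along the sequence. So the law of $\cV^u$ in a fixed ball converges, and $\limsup_n\theta_{G_n}(u)\leq\theta_G(u)$. This proves the convergence at continuity points.

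It remains to show $\limsup_nu_{\star}(G_n)\leq u_{\star}(G)$. Suppose that $\theta_{G_n}(u)>0$ for infinitely many $n$, and let $u_3<u_2<u_1<u$. By part (1) of Proposition~\ref{prop:coupling}, $\theta_{G_n,T}(u_1)>0$ for these $n$ and all $T$ above a bound that does not depend on $n$. By Lemma~\ref{lem:meanfield}, $\theta_{G_n,T}(u_2)\geq c(u_1-u_2)/T$. This bounds the probability of a connection to any fixed distance, so it passes to the limit, and $\theta_{G,T}(u_2)\geq T^{-2}$ for large $T$. Proposition~\ref{prop:main}, applied to the constant sequence $G$, gives $\theta_G(u_3)>0$. As $u_3<u$ was arbitrary, $u_{\star}(G)\geq u$.
\end{proof}

\begin{thebibliography}{DGRST23b}

\bibitem[BNP11]{BNP11}
Itai Benjamini, Asaf Nachmias, and Yuval Peres, \emph{Is the critical percolation probability local?}, Probab. Theory Related Fields \textbf{149} (2011), 261--269.

\bibitem[BS08]{BS08}
Itai Benjamini and Alain-Sol Sznitman, \emph{Giant component and vacant set for random walk on a discrete torus}, J. Eur. Math. Soc. \textbf{10} (2008), 133--172.

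\bibitem[BT16]{BT16}
Emmanuel Breuillard and Matthew Tointon, \emph{Nilprogressions and groups with moderate growth}, Adv. Math. \textbf{289} (2016), 1008--1055.

\bibitem[Cer15]{Cer15}
Rapha\"el Cerf, \emph{A lower bound on the two-arms exponent for critical percolation on the lattice}, Ann. Probab. \textbf{43} (2015), 2458--2480.

\bibitem[CF13]{CF13}
Colin Cooper and Alan Frieze, \emph{Component structure of the vacant set induced by a random walk on a random graph}, Random Structures Algorithms \textbf{42} (2013), 135--158.

\bibitem[\v{C}TW11]{CTW11}
Ji\v{r}\'{i} \v{C}ern\'{y}, Augusto Teixeira, and David Windisch, \emph{Giant vacant component left by a random walk in a random $d$-regular graph}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{47} (2011), 929--968.

\bibitem[DERST26]{DERST26}
Sahar Diskin, Philip Easo, Ritvik Ramanan Radhakrishnan, Benny Sudakov, and Vincent Tassion, \emph{Supercritical sharpness of percolation}, arXiv:2603.03257 (2026).

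\bibitem[DGRS23]{DGRS23}
Hugo Duminil-Copin, Subhajit Goswami, Pierre-Fran\c{c}ois Rodriguez, and Franco Severo, \emph{Equality of critical parameters for percolation of Gaussian free field level sets}, Duke Math. J. \textbf{172} (2023), 839--913.

\bibitem[DGRST23a]{DGRST23a}
Hugo Duminil-Copin, Subhajit Goswami, Pierre-Fran\c{c}ois Rodriguez, Franco Severo, and Augusto Teixeira, \emph{Phase transition for the vacant set of random walk and random interlacements}, arXiv:2308.07919 (2023).

\bibitem[DGRST23b]{DGRST23b}
Hugo Duminil-Copin, Subhajit Goswami, Pierre-Fran\c{c}ois Rodriguez, Franco Severo, and Augusto Teixeira, \emph{Finite range interlacements and couplings}, arXiv:2308.07303 (2023).

\bibitem[DRT19]{DRT19}
Hugo Duminil-Copin, Aran Raoufi, and Vincent Tassion, \emph{Sharp phase transition for the random-cluster and Potts models via decision trees}, Ann. of Math. (2) \textbf{189} (2019), 75--99.

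\bibitem[Eas24]{Eas24}
Philip Easo, \emph{Sharpness and locality for percolation on finite transitive graphs}, arXiv:2408.12039 (2024).

\bibitem[EH23]{EH23}
Philip Easo and Tom Hutchcroft, \emph{The critical percolation probability is local}, arXiv:2310.10983 (2023).

\bibitem[GRS25]{GRS25}
Subhajit Goswami, Pierre-Fran\c{c}ois Rodriguez, and Yuriy Shulzhenko, \emph{Strong local uniqueness for the vacant set of random interlacements}, arXiv:2503.14497 (2025).

\bibitem[LP18]{LP18}
G\"unter Last and Mathew Penrose, \emph{Lectures on the Poisson process}, Cambridge University Press, Cambridge, 2018.

\bibitem[MP05]{MP05}
Ben Morris and Yuval Peres, \emph{Evolving sets, mixing and heat kernel bounds}, Probab. Theory Related Fields \textbf{133} (2005), 245--266.

\bibitem[Szn10]{Sz10}
Alain-Sol Sznitman, \emph{Vacant set of random interlacements and percolation}, Ann. of Math. (2) \textbf{171} (2010), 2039--2087.

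\bibitem[Tei09]{Tei09}
Augusto Teixeira, \emph{Interlacement percolation on transient weighted graphs}, Electron. J. Probab. \textbf{14} (2009), 1604--1628.

\bibitem[TT20]{TT20}
Romain Tessera and Matthew Tointon, \emph{Sharp relations between volume growth, isoperimetry and escape probability in vertex-transitive graphs}, arXiv:2001.01467 (2020).

\bibitem[TW11]{TW11}
Augusto Teixeira and David Windisch, \emph{On the fragmentation of a torus by random walk}, Comm. Pure Appl. Math. \textbf{64} (2011), 1599--1646.

\bibitem[Was13]{Was13}
Tobias Wassmer, \emph{Phase transition for the vacant set left by random walk on the giant component of a random graph}, arXiv:1308.2548 (2013).

\bibitem[Wu00]{Wu00}
Liming Wu, \emph{A new modified logarithmic Sobolev inequality for Poisson point processes and several applications}, Probab. Theory Related Fields \textbf{118} (2000), 427--438.

\end{thebibliography}

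\end{document}
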